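\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof#1:}}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Logarithm laws for arbitrary sets]{Logarithm laws for arbitrary sets, and a random Minkowski theorem on $G/\Gamma$}
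\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a random Minkowski theorem for arbitrary Borel sets of flags on every non-compact irreducible finite-volume quotient of a semisimple group $G$. It comes from an $L^p$ bound, with $p>1$, for centered Siegel transforms, which holds even when their second moments are infinite. As applications, we determine up to a tight error the deepest cusp excursion of $Sx$ for every subset $S\subset G$, and we extend Schmidt's metrical counting theorem to all maximal parabolics.
\end{abstract}

\maketitle

\section{Introduction}

A logarithm law says how far a typical orbit on a non-compact space travels into the cusps. The first such laws concerned geodesic flows (Sullivan~\cite{Su}) and diagonalizable flows (Kleinbock--Margulis~\cite{KM2}).

Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors, and $\Gamma$ is an irreducible non-uniform lattice. We write $X=G/\Gamma$, with base point $x_0$ and invariant probability measure $\mu$. The distance $d$ on $X$ comes from the right-invariant metric given by the Killing form and a Cartan involution.

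\begin{Theorem}[\cite{KM2,AM2,KY1}]\label{old}
There is $k>0$ with $\mu(x:d(x,x_0)>r)\asymp e^{-kr}$ for $r\ge0$. For every unbounded one-parameter subgroup $\{g_t\}$ and almost every $x$,
$$\limsup_{t\to\infty}\frac{d(g_tx,x_0)}{\log t}=\frac1k .$$
\end{Theorem}

For unipotent flows, Athreya and Margulis~\cite{AM2} obtained the value $\alpha/k$ with an undetermined $\alpha\in(0,1]$, and Kelmer and Yu~\cite{KY1} showed that $\alpha=1$. The paper~\cite{AM2} also treats expanding pieces of horospherical subgroups. Each of these arguments depends on the structure of the acting set. On the space of lattices there is a tool which does not.

\begin{Theorem}[Random Minkowski theorem, \cite{AM1}]\label{oldmink}
A random unimodular lattice in $\R^n$ has no non-zero point in a measurable set $A$ with probability at most $C_n/\operatorname{vol}(A)$.
\end{Theorem}

This theorem, like Schmidt's theorem on counting lattice points in arbitrary sets~\cite{Sc}, rests on a second moment estimate going back to Rogers~\cite{Ro}. Second moments have since been studied for vectors of symplectic lattices~\cite{AK,KY2,HK}, for discrete orbits in the plane~\cite{BF}, and for hyperbolic manifolds, light cones and products of copies of $SL(2)$~\cite{KeM,Yu,KY3}.

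In general the second moment is infinite. For instance, a lattice in $\R^4$ has a vector of length at most $\epsilon$ with probability about $\epsilon^4$, and it then has at least about $\epsilon^{-2}$ primitive planes of bounded covolume. Pfitscher~\cite{Pf} gave algebraic criteria for the integrability of general Siegel transforms. Kim~\cite{Ki} computed mean values for sublattices and flags. Pfitscher and Yu~\cite{PY} proved a counting theorem on Grassmannians with the help of $(1+\epsilon)$-moment bounds for balls. To our knowledge, no analog of Theorem~\ref{oldmink} was known for general $G/\Gamma$.

We prove such an analog, and obtain results of three kinds.

\begin{enumerate}
\item \emph{Cusp excursions.} For an arbitrary set of group elements, the deepest excursion is concentrated near a threshold which is defined by volumes alone (Theorem~\ref{excursion}).
\item \emph{Geometry of numbers.} A Borel set of flags is hit with high probability unless it has a cheap cover by partial flags (Theorem~\ref{mink}). Schmidt's theorem holds for all maximal parabolics (Corollary~\ref{schmidt}).
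\item \emph{Siegel transforms.} These results follow from one inequality, which replaces Rogers' formula (Theorem~\ref{Lp}).
\end{enumerate}

\subsection{Organization:} The results are stated in \S\ref{results}. In \S\ref{eis} we use Eisenstein series to get an $L^2$ bound for a modified Siegel transform. In \S\ref{siegel} we undo the modification, at the price of passing to $L^p$. The probabilistic consequences are derived in \S\ref{prob}.

\section{Statement of results}\label{results}

\subsection{Flags}\label{flags}
By Margulis' arithmeticity theorem, up to central isogeny and commensurability we are in one of the following cases.

\medskip\noindent\textbf{Case A.} $G=\bG(\R)$, where $\bG$ is a simply connected, almost $\Q$-simple, $\Q$-isotropic group, and $\Gamma$ is a congruence subgroup. Fix a minimal $\Q$-parabolic $\bP_0$, and let $\bP_i$, $i\in\Delta$, be the maximal $\Q$-parabolics containing it. For each $i$ choose an irreducible $\Q$-representation $W_i$ and a rational vector $e_i$ whose line has stabilizer $\bP_i$. Let $\chi_i$ be the character of $\bP_i$ on this line. Choose a $\Gamma$-stable lattice $W_i(\Z)$ and a Euclidean norm on $W_i(\R)$. For $I\subset\Delta$ put
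$$\cC_I=G\cdot(\pm e_i)_{i\in I}\subset\prod_{i\in I}W_i(\R)/\pm1 .$$
Let $\cV_I\subset\cC_I$ consist of the tuples whose entries are primitive vectors of the lattices $W_i(\Z)$. It is in bijection with $\bG(\Q)/\bP_I(\Q)$, where $\bP_I=\bigcap_{i\in I}\bP_i$.

\medskip\noindent\textbf{Case B.} $G$ has real rank one and $\Gamma$ is arbitrary. Now $\Delta$ has one element. Let $MAN$ be a minimal parabolic, let $e$ span $\bigwedge^{\dim N}\mathfrak n\subset\bigwedge^{\dim N}\mathfrak g$, and let $\chi$ be its weight. Put $\cC_\Delta=G\cdot(\pm e)=G/MN$. Let $\cV_\Delta$ be a union of $\Gamma$-orbits in $\cC_\Delta$, one lying over each cusp.

\medskip
In both cases we call the points of $\cV_I(x):=g\cV_I$ the \emph{flags} of $x=g\Gamma$. For $SL(n,\Z)$ and $W_l=\bigwedge^l\R^n$, they are the flags of primitive sublattices of $g\Z^n$. The \emph{Siegel transform} of a function $f$ on $\cC_I$ is
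$$\widehat f(x)=\sum_{v\in\cV_I(x)}f(v).$$
By unfolding, there is a $G$-invariant measure $m_I$ on $\cC_I$ such that
\begin{equation}\label{mean}\int_X\widehat f\,d\mu=\int_{\cC_I}f\,dm_I .\end{equation}
For $J\subset I$ let $\pi_J:\cC_I\to\cC_J$ be the projection. The \emph{cost} of $A\subset\cC_I$ is
$$\tau(A)=\inf\Big\{\sum_{\emptyset\ne J\subset I}m_J(B_J):\ A\subset\bigcup_{\emptyset\ne J\subset I}\pi_J^{-1}(B_J)\Big\},$$
where the $B_J$ are Borel sets. If $|I|=1$, then $\tau=m_I$ on Borel sets.

\subsection{Cusp excursions}
Regard the $\chi_i$ as linear forms on the Lie algebra $\mathfrak a$ of a maximal split torus, normed by the Killing form. The \emph{depth} of $v\in\cC_\Delta$ is
$$D(v)=\max\Big\{-\sum_ic_i\log\|v_i\|:\ c_i\ge0,\ \Big\|\sum_ic_i\chi_i\Big\|=1\Big\}.$$
Put $\cD_r=\{v:D(v)>r\}$. For a non-empty set $\Sigma\subset G\times\R$ define
$$\beta_\Sigma(x)=\sup_{(g,s)\in\Sigma}\big(d(gx,x_0)-s\big),$$
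$$r(\Sigma)=\inf\Big\{r:\ \tau\Big(\bigcup_{(g,s)\in\Sigma}g^{-1}\cD_{s+r}\Big)\le1\Big\}.$$
For $S\subset G$ we write $\beta_S$ and $r(S)$ when $\Sigma=S\times\{0\}$. Thus $\beta_S(x)$ is the depth of the deepest excursion of $Sx$.

\begin{Theorem}\label{excursion}
There are $C,c>0$, depending only on the data of \S\ref{flags}, such that the following holds for every $\Sigma$. If $r(\Sigma)=\infty$, then $\beta_\Sigma=\infty$ almost everywhere. Otherwise $r(\Sigma)$ is finite, and for all $R\ge0$,
$$\mu\big(x:|\beta_\Sigma(x)-r(\Sigma)|>R\big)\le Ce^{-cR}.$$
\end{Theorem}

\begin{Cor}\label{loglaw}
\begin{enumerate}
\item Let $\{S_t\}_{t>0}$ be any increasing family of non-empty bounded subsets of $G$ with unbounded union. Then $r(S_t)\to\infty$, and for almost every $x$,
$$\beta_{S_t}(x)=r(S_t)+O(\log r(S_t))\qquad(t\to\infty).$$
\item Let $g_n\in G$ and $s_n\in\R$ be any sequences, and let $r_\infty$ be the decreasing limit of $r(\{(g_n,s_n):n\ge N\})$ as $N\to\infty$. Then $\limsup_n(d(g_nx,x_0)-s_n)$ is almost surely $-\infty$, finite, or $+\infty$, according as $r_\infty$ is $-\infty$, finite, or $+\infty$.
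\end{enumerate}
\end{Cor}

\noindent\textbf{Remarks:}
\begin{itemize}
\item These statements hold for every pair $(G,\Gamma)$. Isogeny and commensurability change $d(gx,x_0)$ by a bounded amount, and the center acts trivially on the cones.
\item The sets $S_t$ may be balls in any subgroup, pieces of curves, or discrete sets. In \S\ref{example} we compute $r(S_t)$ for a unipotent flow and recover $\alpha=1$.
\item The Borel--Cantelli theorem of~\cite{KM2} requires $\{g_n\}$ to be exponentially divergent. Part (2) requires nothing of the sequence.
\end{itemize}

\subsection{Geometry of numbers}
From here on we are in Case A or Case B, and $\emptyset\ne I\subset\Delta$.

\begin{Theorem}\label{mink}
There are $C,\delta>0$ such that for every Borel set $A\subset\cC_I$,
$$\mu\big(x:\cV_I(x)\cap A\ne\emptyset\big)\le\tau(A),\qquad\mu\big(x:\cV_I(x)\cap A=\emptyset\big)\le C\tau(A)^{-\delta}.$$
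If $|I|=1$ and $A$ is stable under multiplication by scalars in $(0,1)$, the second bound holds with $\delta=1$.
\end{Theorem}

\begin{Cor}\label{schmidt}
Let $|I|=1$. There is $\eta>0$ such that, for every increasing family of Borel sets $A_T\subset\cC_I$ with $m_I(A_T)=T$, and for almost every $x$,
$$\#\big(\cV_I(x)\cap A_T\big)=T+O(T^{1-\eta}).$$
For primitive sublattices of any fixed rank in a random lattice in $\R^n$, every $\eta<1/n$ is admissible.
\end{Cor}

\noindent\textbf{Remarks:}
\begin{itemize}
\item For $|I|>1$ the cost cannot be replaced by the volume. The preimage of a small open set under a proper projection has infinite volume, but is rarely hit. Theorem~\ref{mink} says that this is the only obstruction. In this it resembles the expectation thresholds of Kahn and Kalai~\cite{KK}.
\item We do not know whether $\delta=1$ is admissible for all Borel sets when $|I|=1$, as it is in Theorem~\ref{oldmink}.
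\end{itemize}

\subsection{Siegel transforms}
For $f\in L^1(\cC_I)$ and $J\subset I$, the \emph{marginal} $f_J$ is defined by $f_J\,m_J=(\pi_J)_*(f\,m_I)$.

\begin{Theorem}\label{Lp}
There are $p>1$ and $C>0$ such that for all $f\in L^1(\cC_I)$,
$$\Big\|\widehat f-\int f\,dm_I\Big\|_{L^p(X)}\le C\sum_{\emptyset\ne J\subset I}\|f_J\|_{L^p(\cC_J)} .$$
For $\Gamma=SL(n,\Z)$ and $|I|=1$, every $p\in(1,\frac n{n-1})$ is admissible.
\end{Theorem}

For $|I|=1$ the right side is $C\|f\|_p$. An inequality of this type is taken as an axiom in~\cite{KS}.

\section{Eisenstein series}\label{eis}

We will find one finite combination of dilations which cancels all the poles that obstruct an $L^2$ bound. The idea of regularizing by an operator that kills unwanted exponents is borrowed from Kudla and Rallis~\cite{KR}. Until \S\ref{rankone} we are in Case A.

\subsection{Adelic cones}\label{adelic}
Fix a Levi subgroup $\bM_0$ of $\bP_0=\bM_0\bN_0$, write $\bP_I=\bM_I\bN_I$ with $\bM_I\supset\bM_0$, and let $\bK=\prod_\nu K_\nu$ be a good maximal compact subgroup of $\bG(\A)$. We may shrink $\Gamma$. So we assume $\Gamma=\bG(\Q)\cap K_f$, where $K_f=\prod_{\nu<\infty}K'_\nu$ is open in $\prod_{\nu<\infty}K_\nu$ and preserves the lattices $W_i(\Z)$. By strong approximation, $X=K_f\backslash\bG(\A)/\bG(\Q)$.

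Let $\bP_I(\A)^1$ be the common kernel of the $|\chi_i|$, $i\in I$, and put
$$\tC_I=K_f\backslash\bG(\A)/\bP_I(\A)^1,\qquad\theta f(g)=\sum_{\gamma\in\bG(\Q)/\bP_I(\Q)}f(g\gamma).$$
For $F\in C_c(X)$ let $F^I(g)$ be the mean of $F(gy)$ over $y\in\bP_I(\A)^1/\bP_I(\Q)$. We normalize the invariant measure on $\tC_I$ so that
\begin{equation}\label{unfold}\int_XF\cdot\theta f\,d\mu=\int_{\tC_I}F^If .\end{equation}
In particular $\|\theta f\|_1\le\|f\|_1$. Marginals on the spaces $\tC_J$ are defined as before. The space $\tC_\emptyset$ is a point, and $\theta f_\emptyset=\int f$.

Let $\|\cdot\|_f$ be the finite adelic norm attached to $W_i(\Z)$, and define
$$\varpi:\tC_I\to\cC_I,\qquad\varpi(g)=\big(\pm\|g_fe_i\|_f\,g_\infty e_i\big)_{i\in I}.$$
The space $\tC_I$ is a finite union of $G$-orbits, indexed by $K_f\backslash\bG(\A_f)/\bP_I(\A_f)$. The map $\varpi$ identifies each of them with $\cC_I$, multiplies its measure by a constant, and commutes with the projections. Also $\|\gamma e_i\|_f\,\gamma e_i$ is primitive for $\gamma\in\bG(\Q)$. Hence
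\begin{equation}\label{dictionary}\theta(f\circ\varpi)=\widehat f,\qquad\|(f\circ\varpi)_J\|_p\le C\|f_J\|_p .\end{equation}

For $t\in\R^I$ let $a_t$ be the element of the connected real split center of $\bM_I$ with $\chi_i(a_t)=e^{t_i}$. The dilation $g\mapsto ga_t$ of $\tC_I$ corresponds to $v_i\mapsto e^{t_i}v_i$ on $\cC_I$. It multiplies volumes by $e^{\kappa\cdot t}$, where $\kappa_i>0$ and $\sum\kappa_i\chi_i=2\rho_I$ is the sum of the roots in $\bN_I$. Put
$$T_tf(g)=e^{-\kappa\cdot t}f(ga_{-t}).$$
This operator pushes densities forward, so it commutes with taking marginals, and
\begin{equation}\label{norm}\|T_tf\|_p=e^{-(1-1/p)\kappa\cdot t}\|f\|_p .\end{equation}

A \emph{filter} is a finite product $Q=\prod(1-e^{-b}T_{-a})$, with $0\ne a\in\R_{\ge0}^I$ and $b\ge0$ in each factor, where $b=0$ is allowed only when $a$ lies on a coordinate axis. Its \emph{symbol} is
$$Q(z)=\prod\big(1-e^{-b-a\cdot(z-\kappa)}\big),\qquad z\in\mathbb C^I.$$

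\begin{Prop}\label{L2}
There is a filter $Q$ such that $\|\theta Qf\|_2\le C\|f\|_2$ for all $f\in L^1\cap L^2(\tC_I)$.
\end{Prop}

\subsection{Constant terms}
Choose $K_\nu$-invariant norms with $\|e_i\|_\nu=1$, equal to the lattice norms for almost all $\nu$. Put $|g|_i=\prod_\nu\|g_\nu e_i\|_\nu$ and $|g|^{-z}=\prod_i|g|_i^{-z_i}$. Fix a finite set of places $\cS\ni\infty$ outside which all our data are unramified. This includes $K'_\nu=K_\nu$, and that $K_\nu$ contains fixed rational representatives of the Weyl group. Let
$$\varphi(g)=\prod_{\nu\in\cS}\varphi_\nu(g_\nu\bP_I),$$
where $\varphi_\infty$ is $K_\infty$-finite and the other $\varphi_\nu$ are $K'_\nu$-invariant. The Eisenstein series
$$E(g,z)=\sum_{\gamma\in\bG(\Q)/\bP_I(\Q)}\varphi(g\gamma)|g\gamma|^{-z}$$
converges when $\re z_i>\kappa_i$ for all $i$. By the Bruhat decomposition, its constant term along $\bN_0$ is $\sum_wJ_w(g,z)$, where
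$$J_w(g,z)=\int_{\bar\bN_w(\A)}\varphi(gwn)|gwn|^{-z}\,dn,\qquad\bar\bN_w=\bar\bN_I\cap w^{-1}\bN_0w .$$
Here $\bar\bN_I$ is opposite to $\bN_I$, and $w$ runs over the shortest representatives of the Weyl group over $\Q$ modulo that of $\bM_I$.

Call a function of $z$ \emph{tame} if it is holomorphic and polynomially bounded on the tube $\{\kappa_i/2\le\re z_i\le\kappa_i+1,\ i\in I\}$.

\begin{lemma}\label{tame}
There is a filter $Q$, independent of $\varphi$, such that every $Q(z)J_w(g,z)$ continues to a tame function, locally uniformly in $g$.
\end{lemma}

\pf{} Right translation of $g$ by $\bP_0(\A)$ multiplies $J_w$ by a character whose logarithm is affine in $z$ with real coefficients. So we may take $g\in\bK$. Then $J_w$ is a product of local integrals. Note that a pole along $\ell(z):=b+a\cdot(z-\kappa)=0$ is cancelled by one factor of a filter, since $(1-e^{-\ell})/\ell$ is tame.

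Choose a maximal torus of $\bM_0$ and a Borel subgroup $B\subset\bP_0$ containing it, over $\bar\Q$. Let $\rho$ and $\rho_M$ be the half sums of the positive roots of $\bG$ and $\bM_I$, so that $\rho=\rho_I+\rho_M$. The local integrals are standard intertwining integrals with parameter
$$\lambda_z=\sum z_i\chi_i-\rho .$$
If $w_M$ is the longest element of the absolute Weyl group of $\bM_I$, then $\lambda_\kappa=\rho_I-\rho_M=w_M\rho$. Hence for every root $\alpha$ in $\bN_I$,
\begin{equation}\label{height}\langle\lambda_\kappa,\alpha^\vee\rangle=\operatorname{height}(w_M\alpha^\vee)\ge1 .\end{equation}
A local intertwining integral converges absolutely when the real part of its parameter is positive on the roots involved (\cite[Ch.~VII]{Kn}, \cite{Ca}). So each local integral converges at $z=\kappa$.

\medskip\noindent\emph{Places in $\cS$.} We use the method of Atiyah and Igusa~\cite{At,Ig}. By resolution of singularities, $\bar\bN_w$ has a smooth projective compactification $Z$ whose boundary has simple normal crossings, and on which $n\mapsto n\bP_I$ extends to a morphism.

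The $e_i$-coordinate of $ne_i$ equals $1$. Therefore $\|g_\nu wne_i\|_\nu^{-1}$ is the norm of a section of a line bundle on $Z$ which vanishes only on the boundary. Haar measure is given by a rational differential form whose divisor lies in the boundary. A partition of unity on $Z(\Q_\nu)$ thus writes the local integral as a finite sum of terms
$$\int\psi(u,z)\prod_j|u_j|_\nu^{\,a_j\cdot z+b_j}\,du,\qquad a_j\in\R_{\ge0}^I .$$
The charts and the exponents do not depend on $\varphi$ or $g$. The function $\psi$ is compactly supported in $u$, and is smooth, or locally constant if $\nu<\infty$. It and its $u$-derivatives are tame in $z$. Convergence at $z=\kappa$ for $\varphi=1$ gives $a_j\cdot\kappa+b_j+1>0$.

If $\nu<\infty$, summing geometric series gives a tame function divided by $\prod_j(1-\nu^{-(a_j\cdot z+b_j+1)})$. If $\nu=\infty$, integrating by parts $L$ times in each variable gives a tame function divided by $\prod_j\prod_{l=1}^L(a_j\cdot z+b_j+l)$, where $L$ depends only on the tube and the exponents. All non-constant denominators are cancelled by filter factors with $b>0$.

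\medskip\noindent\emph{Places outside $\cS$.} Let $\Psi$ be the set of absolute roots whose negatives occur in $\bar\bN_w$. For $a\in\Z_{\ge0}^I$ and $h\in\frac12\Z$, let $U_{a,h}$ be the sum of the root spaces of the dual Lie algebra for those $\alpha^\vee$ with
$$\alpha\in\Psi,\qquad(\langle\chi_i,\alpha^\vee\rangle)_{i\in I}=a,\qquad\langle\rho_M,\alpha^\vee\rangle=h .$$
Since $\bP_I$ and $w$ are rational, $U_{a,h}$ is stable under the pinned Galois action. For these roots, $\langle\lambda_z,\alpha^\vee\rangle$ equals
$$\ell_{a,h}(z)=a\cdot(z-\kappa/2)-h .$$
By the Gindikin--Karpelevich formula for unramified groups~\cite{L1,Ca,Lai}, the product of the local integrals outside $\cS$ is a constant multiple of
\begin{equation}\label{GK}\prod_{a,h}\frac{L^{\cS}(\ell_{a,h}(z),U_{a,h})}{L^{\cS}(\ell_{a,h}(z)+1,U_{a,h})},\end{equation}
where $L^{\cS}$ denotes a partial Artin $L$-function. We must show that zeros of the denominators do no harm. The mechanism, a principal $\mathfrak{sl}_2$, is the one used for split groups in~\cite{BK,He}.

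The set $\Psi$ consists of the $B$-positive roots which are negative for the Borel subgroup $B'=(B\cap\bM_0)\,w^{-1}\bN_0w$. Since $w$ is shortest in its coset, $B$ and $B'$ have the same intersection with $\bM_I$. So if $\alpha\in\Psi$, if $\beta$ is a positive root of $\bM_I$, and if $\alpha^\vee-\beta^\vee$ is a coroot, then its root is again in $\Psi$.

Let $Y$ be the sum of the pinned negative simple root vectors of the dual Levi algebra. It is Galois invariant, and by the last paragraph it maps $U_{a,h}$ into $U_{a,h-1}$. It lies in an $\mathfrak{sl}_2$-triple with semisimple element $2\rho_M$, so this map is injective for $h>0$. Since $\ell_{a,h}+1=\ell_{a,h-1}$, every denominator of (\ref{GK}) with $h>0$ cancels into a numerator. What remains is a product of
\begin{enumerate}
\item[(i)] factors $L^{\cS}(\ell_{a,h}(z),U')$, with $U'$ a quotient of $U_{a,h}$;
\item[(ii)] factors $L^{\cS}(\ell_{a,h}(z)+1,U_{a,h})^{-1}$, with $h\le0$.
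\end{enumerate}

Now $\bG$ is the restriction of scalars of an absolutely almost simple group over a number field $\mathbb F$. All our Galois representations are induced from representations of $\operatorname{Gal}(\bar\Q/\mathbb F)$ which factor through the automorphism group of a connected Dynkin diagram, a subgroup of $S_3$. Irreducible representations of subgroups of $S_3$ are monomial. So our $L$-functions are products of Hecke $L$-functions of finite order characters. These are polynomially bounded in vertical strips, apart from a possible pole at $1$. Their reciprocals are holomorphic and polynomially bounded on $\re s\ge1$.

In (ii) the argument has real part at least $1$ on the tube, so these factors are tame. In (i) the only pole is along $\ell_{a,h}(z)=1$, that is, along $b+a\cdot(z-\kappa)=0$ with $b=\ell_{a,h}(\kappa)-1$. By (\ref{height}) we have $b\ge0$, with equality only if $w_M\alpha$ is simple. In that case exactly one $\langle\chi_i,\alpha^\vee\rangle=\langle\chi_i,w_M\alpha^\vee\rangle$ is non-zero. So these poles too are cancelled by a filter.\qed

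\subsection{Proof of Proposition~\ref{L2}}
We use two standard results, transposed to $\bG(\A)/\bG(\Q)$. Integrals over vertical spaces are taken against $(2\pi)^{-|I|}d\operatorname{Im}z$.

The first is part of Langlands' spectral decomposition (\cite{L2}, \cite[Theorem 7.2]{Ar}), applied to the constant function on $\bM_I(\A)^1/\bM_I(\Q)$. The series $E(g,z)$ continues meromorphically, and is regular on $\re z=\kappa/2$. For smooth compactly supported $\xi_1,\dots,\xi_n$, and series $E_j$ formed from $\varphi_1,\dots,\varphi_n$,
\begin{equation}\label{langlands}
\Big\|\int_{\re z=\kappa/2}\sum_j\xi_j(z)E_j(\cdot,z)\Big\|_{2}^2\le C\int_{\re z=\kappa/2}\Big\|\sum_j\xi_j(z)\varphi_j\Big\|_{L^2(\bK)}^2 .
\end{equation}
The constant $C$ does not depend on the $\varphi_j$ or the $\xi_j$.

The second is~\cite[I.3.4]{MW}. A locally integrable function of moderate growth vanishes if its constant term along every standard parabolic, including $\bG$, is orthogonal to the cusp forms of the Levi subgroup.

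Let $f(g)=\sum_jh_j(\log|g|)\varphi_j(g)$ be a finite sum, with $h_j\in C_c^\infty(\R^I)$. Such functions are dense in $L^1\cap L^2$. As $\theta Q$ is continuous on $L^1$, by Fatou's lemma it is enough to treat them. Put $\tilde h_j(z)=\int h_j(t)e^{z\cdot t}dt$, which decreases rapidly in vertical strips. The operator $T_t$ multiplies $\tilde h_j$ by $e^{(z-\kappa)\cdot t}$. With $Q$ as in Lemma~\ref{tame} and $\sigma_i=\kappa_i+1$, Fourier inversion gives
$$\theta Qf=\int_{\re z=\sigma}Q(z)\sum_j\tilde h_j(z)E_j(\cdot,z).$$
Let $\Phi$ be the same integral over $\re z=\kappa/2$, defined as the $L^2$ limit of smooth truncations. By (\ref{langlands}) and Plancherel's formula, the limit exists and $\|\Phi\|_2\le C\|f\|_2$.

We claim that $\theta Qf=\Phi$. Since $\bN_0(\A)/\bN_0(\Q)$ is compact, taking the constant term along $\bN_0$ commutes with these limits. The two constant terms are therefore integrals of the same function over $\re z=\sigma$ and over $\re z=\kappa/2$. By Lemma~\ref{tame} we may shift one contour to the other, so they agree.

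Along a non-minimal parabolic, the constant term of $E_j(\cdot,z)$ is a sum of characters and Eisenstein series of the Levi subgroup, so it is orthogonal to cusp forms. Equivalently, $E_j(\cdot,z)$ is orthogonal to the rapidly decreasing pseudo-Eisenstein series built from those cusp forms. This property passes to $\theta Qf$ and to $\Phi$.

Finally, $\theta Qf$ has moderate growth, and so does the convolution of $\Phi$ with any smooth compactly supported function. Every such convolution of $\theta Qf-\Phi$ thus vanishes, which proves the claim.\qed

\subsection{$\R$-rank 1}\label{rankone}
In Case B we put $\tC_\Delta=\cC_\Delta$ and $\theta f=\widehat f$. Here $\kappa=1$. Let us check Proposition~\ref{L2}.

We may treat each $\Gamma$-orbit in $\cV_\Delta$ separately and multiply the resulting filters. After conjugating and dilating, the orbit is $\Gamma e$. Let $f$ be smooth, $K$-finite and compactly supported. By unfolding, $\|\theta f\|_2^2$ is a constant times the inner product of $f$ with the mean $(\theta f)^\Delta$ of $\theta f$ over $MN/(\Gamma\cap MN)$.

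Write $f_z(v)=\int f(e^tv)e^{zt}dt$. The Bruhat decomposition gives
$$(\theta f)^\Delta=\int_{\re z=2}\big(f_z+\phi(z)\mathcal J(z)f_z\big).$$
Here $\mathcal J(z)$ is the standard intertwining operator, normalized to fix the spherical vector. The scalar $\phi(z)$ does not depend on $f$, and is a diagonal entry of the spherical scattering matrix.

On each $K$-type, $\mathcal J(z)$ is rational, has no poles in $\re z\ge1/2$, and is unitary on $\re z=1/2$ \cite{Ko,Kn}. In the strip $1/2\le\re z\le2$ the function $\phi$ has finitely many poles, all in $(1/2,1]$, and it is bounded away from them \cite{L2,Wa}. Let $Q$ have a factor $1-e^{-(1-z_0)}T_{-1}$ for each pole $z_0$, counted with multiplicity. Replace $f$ by $Qf$ and shift the contour to $\re z=1/2$. Plancherel's formula gives $\|(\theta Qf)^\Delta\|_2\le C\|f\|_2$, and hence $\|\theta Qf\|_2^2\le C\|f\|_2^2$.\qed

\section{Siegel transforms}\label{siegel}

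We now remove the filter. Factors with $b>0$ are invertible on $L^p$ for $p$ near $1$. Factors with $b=0$ account for the marginals.

\subsection{Equidistribution}

\begin{lemma}\label{equi}
Let $i\in I$ and $J=I\setminus\{i\}$, and let $t$ tend to $+\infty$ along the $i$-th axis. For $f\in C_c(\tC_I)$ and $F\in C_c(X)$,
$$\int_XF\cdot\theta T_tf\,d\mu\longrightarrow\int_XF\cdot\theta f_J\,d\mu .$$
\end{lemma}

\pf{} By (\ref{unfold}) and dominated convergence, it suffices to show that $F^I(ga_t)\to F^J(g)$ for each $g$. We use the following consequence of mixing~\cite[\S2.2]{KM1}. On the quotient of a semisimple group without compact factors by an irreducible lattice, the $a_t$-translates of any open bounded piece of an orbit of the expanding horospherical subgroup equidistribute. This settles Case B, one cusp at a time.

In Case A, let $\bP'=\bP_I\cap\bM_J$, a maximal parabolic of $\bM_J$. Let $\bH$ be the $\Q$-simple factor of the derived group of $\bM_J$ which is not contained in $\bP'$. It is simply connected and isotropic. We have $a_t\in\bH(\R)$, and the expanding horospherical subgroup of $a_t$ is the group of real points of the unipotent radical of $\bP'$.

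For $y\in\bM_J(\A)^1/\bM_J(\Q)$ let $\psi(y)$ be the mean of $F(gyn)$ over $n\in\bN_J(\A)/\bN_J(\Q)$. This function is bounded and continuous, and it is invariant under an open compact subgroup of $\bH(\A_f)$. Moreover
$$F^I(ga_t)=\int_{\bP'(\A)^1/\bP'(\Q)}\psi(a_ty)\,dy .$$
By strong approximation, each $\bH(\A)$-orbit, taken modulo that compact subgroup, is the quotient of $\bH(\R)$ by an irreducible lattice. The measure $dy$ is invariant under the expanding subgroup. So the integral converges to $\int\bar\psi(y)\,dy$, where $\bar\psi(y)$ is the mean of $\psi$ on the orbit $\bH(\A)y$.

As a functional of $\psi$, this limit is a probability measure invariant under $\bH(\A)$ and $\bP'(\A)^1$. These groups generate $\bM_J(\A)^1$, because $\bH(\A)$ is transitive on $\bM_J(\A)/\bP'(\A)$ and contains every $a_t$ on the $i$-th axis. The limit is therefore Haar measure, and its value on $\psi$ is $F^J(g)$.\qed

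\subsection{Proof of Theorem~\ref{Lp}}
In analogy with the Hoeffding decomposition, put
$$\Theta_If=\sum_{J\subset I}(-1)^{|I\setminus J|}\,\theta f_J .$$
Then $\|\Theta_If\|_1\le2^{|I|}\|f\|_1$, and by M\"obius inversion
\begin{equation}\label{mobius}\theta f-\int f=\sum_{\emptyset\ne J\subset I}\Theta_Jf_J .\end{equation}
Let $t\to+\infty$ along the $i$-th axis. If $i\notin J$, then $(T_tf)_J=f_J$. By Lemma~\ref{equi}, the terms of $\Theta_IT_tf$ indexed by $J$ and $J\cup\{i\}$ cancel in the limit. So for $f\in C_c(\tC_I)$,
\begin{equation}\label{weak}\int_XF\cdot\Theta_IT_tf\,d\mu\longrightarrow0\qquad(F\in C_c(X)).\end{equation}

Let $Q$ be the filter of Proposition~\ref{L2}, and let $Q_0$ be the product of its factors with $b>0$.

\begin{lemma}\label{reduced}
For $f\in L^1\cap L^2(\tC_I)$ we have $\|\Theta_IQ_0f\|_2\le C\|f\|_2$.
\end{lemma}

\pf{} We may take $f\in C_c$. The operators $T_t$ commute and are bounded on $L^2$, and $1-T_a=-T_a(1-T_{-a})$. So Proposition~\ref{L2} holds with $Q$ replaced by
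$$Q_1=Q_0\prod_j(1-T_{a_j}),$$
where the $a_j$ lie on the positive coordinate axes. By adding factors we arrange that every axis occurs. Then all proper marginals of $Q_1f$ vanish, so $\Theta_IQ_1f=\theta Q_1f$. Thus $\Theta_IQ_1$ is bounded in the $L^2$ norm.

We remove the factors $1-T_{a_j}$ one at a time. Suppose that $\Theta_IQ'(1-T_a)$ is bounded, where $Q'$ is a finite combination of dilations. Then
$$\Theta_IQ'f-\Theta_IT_{Na}Q'f=\Theta_IQ'(1-T_a)\sum_{n=0}^{N-1}T_{na}f .$$
By (\ref{norm}), the right side has $L^2$ norm at most $C(1-e^{-\kappa\cdot a/2})^{-1}\|f\|_2$, for every $N$. Pair with $F\in C_c(X)$ and let $N\to\infty$. By (\ref{weak}), $\Theta_IQ'f$ satisfies the same bound.\qed

\medskip
The operator $\Theta_IQ_0$ is bounded on $L^1$ and on $L^2$. By the Riesz--Thorin theorem it is bounded on $L^p$ for $1\le p\le2$. Choose $p\in(1,2]$ so that
\begin{equation}\label{choice}(1-1/p)\,\kappa\cdot a<b\quad\text{for every factor }1-e^{-b}T_{-a}\text{ of }Q_0 .\end{equation}
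By (\ref{norm}), each factor is inverted by a Neumann series which converges on both $L^1$ and $L^p$. Hence for $f\in L^1\cap L^p$,
$$\|\Theta_If\|_p=\|\Theta_IQ_0(Q_0^{-1}f)\|_p\le C\|f\|_p .$$
Take $p$ so close to $1$ that this holds with any non-empty $J\subset I$ in place of $I$. The inequality of the theorem now follows from (\ref{mobius}) and (\ref{dictionary}).

For $\Gamma=SL(n,\Z)$ and $|I|=1$, take $W_l=\bigwedge^l$ and $\cS=\{\infty\}$. Then $\kappa=n$ and
$$\langle\lambda_z,\alpha^\vee\rangle=z-n+\operatorname{height}(w_M\alpha^\vee).$$
The factors of $Q_0$ coming from (\ref{GK}) have $a=1$ and $b\ge1$. The real integral converges for $z>n-1$, so the factors coming from it have $b\ge a$. Thus (\ref{choice}) holds whenever $1-1/p<1/n$. Other choices of $W_l$ only change the radial coordinate on the cone.\qed

\section{Borel--Cantelli arguments}\label{prob}

\subsection{Proof of Theorem~\ref{mink}}
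Since $\pi_J\cV_I(x)\subset\cV_J(x)$, the first bound follows from (\ref{mean}).

For the second, let $Z$ be the set of $x$ with no flag in $A$, and suppose that $\epsilon=\mu(Z)>0$. Let $p'$ be the exponent conjugate to $p$. For bounded $f$ of compact support put
$$\Lambda(f)=\int_Z\Big(\widehat f-\int f\,dm_I\Big)\,d\mu .$$
Theorem~\ref{Lp} and H\"older's inequality give $|\Lambda(f)|\le C\epsilon^{1/p'}\sum_J\|f_J\|_p$, where $J$ runs over the non-empty subsets of $I$. By the Hahn--Banach theorem there are $u_J\in L^{p'}(\cC_J)$ such that
$$\|u_J\|_{p'}\le C\epsilon^{1/p'},\qquad\Lambda(f)=\int f\cdot\sum_Ju_J\circ\pi_J\,dm_I .$$
If $f$ vanishes outside $A$, then $\Lambda(f)=-\epsilon\int f$. Therefore $\sum_Ju_J\circ\pi_J=-\epsilon$ almost everywhere on $A$. It follows that the preimages of the sets
$$B_J=\{|u_J|\ge2^{-|I|}\epsilon\}$$
cover $A$, once we add a null set to $B_I$. By Chebyshev's inequality, $\tau(A)\le C\epsilon^{1-p'}$. This is the second bound, with $\delta=p-1$.

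Finally, suppose that $|I|=1$ and that $A$ is stable under contraction. By exhaustion we may assume $m_I(A)<\infty$. The function $f=Q_01_A$ vanishes outside $A$, and its integral is $m_I(A)\prod(1-e^{-b})$. On $Z$ we have $\widehat f=0$. So Lemma~\ref{reduced} gives $\epsilon\,m_I(A)^2\le Cm_I(A)$.\qed

\subsection{Proof of Corollary~\ref{schmidt}}
We follow Schmidt~\cite{Sc}. Let $\mathcal E(s,t)$ be the number of flags of $x$ in $A_t\setminus A_s$, minus $t-s$. By Theorem~\ref{Lp}, $\|\mathcal E(s,t)\|_p^p\le C(t-s)$.

Let $\mathcal E_n$ be the sum of $|\mathcal E(s,t)|^p$ over the dyadic intervals $[s,t]\subset[0,2^n]$ of length at least $1$. Then $\int\mathcal E_n\,d\mu\le C(n+1)2^n$. By the Borel--Cantelli lemma, almost surely $\mathcal E_n\le n^32^n$ for all large $n$.

For an integer $T\le2^n$, the interval $[0,T]$ is a union of at most $n+1$ such intervals. H\"older's inequality gives $|\mathcal E(0,T)|\le Cn^32^{n/p}$. Monotonicity extends this to real $T$. Thus every $\eta<1-1/p$ is admissible.\qed

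\subsection{Cusp excursions}

\begin{lemma}\label{depth}
There is $C_0$ such that $\big|d(x,x_0)-\max_{v\in\cV_\Delta(x)}D(v)\big|\le C_0$ for all $x\in X$.
\end{lemma}

\pf{} In Case B this is the description of the cusps in~\cite{GR}. In Case A, reduction theory writes $x=k_0\exp(-H)\omega q\Gamma$. Here $k_0$ lies in a maximal compact subgroup, $H$ is within bounded distance of the positive chamber of $\mathfrak a$, $\omega$ lies in a fixed compact subset of $\bP_0(\R)$, and $q$ lies in a fixed finite subset of $\bG(\Q)$. By Siegel's conjecture, proved in~\cite{Le}, we have $d(x,x_0)=\|H\|+O(1)$.

The element $\exp(-H)\omega\exp(H)$ is bounded, and $\chi_i$ is the highest weight of $W_i$. So every non-zero vector of $k_0\exp(-H)\omega qW_i(\Z)$ has norm $\gg e^{-\chi_i(H)}$. The flag given by the primitive multiples of the vectors $q^{-1}e_i$ attains all these bounds at once, up to constants. The $\chi_i$ generate the positive chamber as a cone. Hence the maximum of $D$ is $\|H\|+O(1)$.\qed

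\pf{ of Theorem~\ref{excursion}} Let $A(r)=\bigcup_{(g,s)\in\Sigma}g^{-1}\cD_{s+r}$, an open set, and let $\tau_r=\tau(A(r))$. By (\ref{mean}), $A(r)$ is hit with positive probability, so $\tau_r>0$.

Multiplying every coordinate of $v$ by $e^{-t}$, with $t\ge0$, increases $D(v)$ by an amount between two positive constant multiples of $t$. This dilation commutes with $G$, and it contracts every $m_J$ exponentially. Consequently there are $c_1,c_2>0$, independent of $\Sigma$, with
$$e^{-c_2R}\tau_r\le\tau_{r+R}\le e^{-c_1R}\tau_r\qquad(R\ge0).$$
So either $\tau_r=\infty$ for all $r$, or else $r(\Sigma)$ is finite and $\tau_{r(\Sigma)}=1$. Lemma~\ref{depth} and Theorem~\ref{mink} give, for every $r$,
$$\mu(\beta_\Sigma>r+C_0)\le\tau_r,\qquad\mu(\beta_\Sigma<r-C_0)\le C\tau_r^{-\delta}.$$
If $\tau_r=\infty$ for all $r$, the second inequality shows that $\beta_\Sigma=\infty$ almost everywhere. Otherwise take $r=r(\Sigma)+R$ in the first inequality and $r=r(\Sigma)-R$ in the second.\qed

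\pf{ of Corollary~\ref{loglaw}} (1) The numbers $r(S_t)$ are non-decreasing, and they are finite because $\beta_{S_t}$ is. By mixing, $\beta_{S_t}\to\infty$ almost everywhere. Theorem~\ref{excursion} then forces $r(S_t)\to\infty$.

Fix $n$, and let $t$ range over the parameters with $n\le r(S_t)<n+1$. The events $\{\beta_{S_t}>n+1+R\}$ are monotone in $t$, and so are the events $\{\beta_{S_t}<n-R\}$. Their union therefore has measure at most $2Ce^{-cR}$. Take $R=2c^{-1}\log n$ and apply the Borel--Cantelli lemma.

(2) Let $\Sigma_N=\{(g_n,s_n):n\ge N\}$. The $\limsup$ is the decreasing limit of the functions $\beta_{\Sigma_N}$. If every $r(\Sigma_N)$ is infinite, so is every $\beta_{\Sigma_N}$, almost surely. Otherwise the variables $\beta_{\Sigma_N}-r(\Sigma_N)$ are tight for large $N$, by Theorem~\ref{excursion}, and the claim follows.\qed

\subsection{Unipotent flows}\label{example}
To illustrate the threshold, let $\{u_t\}$ be a non-trivial unipotent subgroup and $S_T=\{u_t:0\le t\le T\}$, with $T\ge1$. The tail estimate in Theorem~\ref{old} gives $\mu(\beta_{S_T}>r)\ll Te^{-kr}$.

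By reduction theory, $k$ is the minimum of $2\rho$ on the unit vectors of the positive chamber (see~\cite[\S5]{KM2}). This minimum is attained on an edge. So for some $i$, the ball $B\subset\cC_{\{i\}}$ of radius $e^{-r\|\chi_i\|}$ has measure $\asymp e^{-kr}$.

For almost every $v$, the map $t\mapsto u_tv$ is a non-constant polynomial. Hence there are a number $L$ and a subset of the unit ball of positive measure whose translates by the $u_{jL}$, $j\in\Z$, are disjoint. After dilating, we see that $S_T^{-1}B$ has measure $\gg Te^{-kr}$. If $x$ has a flag in this set, then $\beta_{S_T}(x)\ge r-C_0$. Theorems~\ref{mink} and~\ref{excursion} now give $r(S_T)=\frac1k\log T+O(1)$. With Corollary~\ref{loglaw}, this recovers the value $\alpha=1$ of~\cite{KY1}.

\end{document}
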